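# Symplectic embeddings of polydisks with a universal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guth proved that volume and Gromov's non-squeezing theorem are the only obstructions to symplectically embedding one polydisk into another, up to a dilation factor depending on the dimension. We show that this factor can be chosen independently of the dimension. We deduce that embeddings in either direction between a polydisk and an arbitrary convex toric domain are determined, up to a universal constant, by volume and one capacity. The main step embeds the product of a unit disk with any number of punctured tori of unit area into a cube of bounded size. It uses an error-correcting code to separate exponentially many sheets of an immersion at once.

## 1. Introduction and Main Result

### 1.1 Motivation

How large must one polydisk be in order to contain a symplectic copy of another? Exact answers are rare, even in dimension four. This paper gives an answer that is correct up to one constant factor in all dimensions simultaneously.

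We write $D(a)$ for the open disk of area $a$, and put
$$P(a)=D(a_1)\times\dots\times D(a_n),\qquad E(a)=\Big\{z\in\mathbb C^n \ \Big|\ \sum_i \pi|z_i|^2/a_i<1\Big\}$$
for $a\in\mathbb R^n_{>0}$. The ball $E(c,\dots,c)$ is denoted by $B^{2n}(c)$, and a once-punctured torus of area $c$ by $\Sigma(c)$. The notation $X\hookrightarrow Y$ means that $X$ embeds symplectically into $Y$.

If $P(a)\hookrightarrow P(b)$, then $\prod a_i\le\prod b_i$ by conservation of volume, and $\min a_i\le\min b_i$ by the non-squeezing theorem of M. Gromov [Gr]. The constructions of L. Traynor [Tr] show that for $n=2$ these conditions are sufficient up to a constant. Building on a linear construction of L. Polterovich, L. Guth extended this to each fixed dimension:

**Theorem 1.1** ([Gu, Section 3]). *For each $n$ there is a constant $C(n)$ such that $P(a)\hookrightarrow P(C(n)\,b)$ whenever $a,b\in\mathbb R^n_{>0}$ satisfy $\min a_i\le\min b_i$ and $\prod a_i\le\prod b_i$.*

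R. Hind and E. Kerman [HK] found an obstruction which forces $C(n)\ge2$ for $n\ge3$. On the constructive side, Guth's proof uses a small factor as a catalyst to shrink a large one. The catalyst grows each time it is used, so the resulting constant is unbounded in $n$. The same loss appears in the work of Á. Pelayo and S. Vũ Ngọc [PV], who answered a question of Hofer by embedding $D(1)\times\mathbb C^{n-1}$ into $B^{2n-2}(c)\times\mathbb C$ with $c=2^{n-1}+2^{n-2}-2$.

This leaves open whether new obstructions of unbounded strength appear as the dimension grows. For comparison, S. Artstein-Avidan, V. Milman and Y. Ostrover [AMO] proved that the volume–capacity inequality for convex bodies holds with a constant independent of the dimension.

### 1.2 Main Results

We show that there are no such obstructions for polydisks.

**Theorem 1.2.** *There is a constant $C$ such that for every $n$ and all $a,b\in\mathbb R^n_{>0}$ with $\min a_i\le\min b_i$ and $\prod a_i\le\prod b_i$,*
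$$P(a)\hookrightarrow P(Cb).$$

In particular, every bounded part of $D(1)\times\mathbb C^{n-1}$ embeds into $D(C)^{n-1}\times\mathbb C$, and hence into $B^{2n-2}(C(n-1))\times\mathbb C$. Our constant is very large, and we make no attempt to optimize it.

Either polydisk may be replaced by a convex toric domain. Let $\Omega$ be the intersection of $\mathbb R^n_{\ge0}$ with a convex body that is invariant under sign changes of the coordinates. The *convex toric domain* $X_\Omega$ is the interior of $\{z\mid(\pi|z_1|^2,\dots,\pi|z_n|^2)\in\Omega\}$. Its volume is $\operatorname{vol}(\Omega)$. Let $c(\Omega)$ be the shortest intercept of $\Omega$ on a coordinate axis, and let $d(\Omega)$ be the largest $t$ with $(t,\dots,t)\in\Omega$.

**Theorem 1.3.** *There is a constant $C'$ such that the following hold for all convex toric domains in all dimensions.*

1. *If $\min a_i\le d(\Omega)$ and $\prod a_i\le\operatorname{vol}(\Omega)$, then $P(a)\hookrightarrow X_{C'\Omega}$.*
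2. *If $c(\Omega)\le\min b_i$ and $\operatorname{vol}(\Omega)\le\prod b_i$, then $X_\Omega\hookrightarrow P(C'b)$.*

In each case the hypotheses are necessary for an embedding without dilation. Besides volume, this uses the computation of the cube capacity by J. Gutt and M. Hutchings [GH, Theorem 1.18] in the first case, and non-squeezing in the second.

Theorem 1.2 rests on the following:

**Proposition 1.4.** *There is an integer $K\ge2$ such that $D(1)\times\Sigma(1)^r\hookrightarrow D(K)^{r+1}$ for every $r\ge0$.*

A punctured torus immerses in the plane with one crossing, so a product of $m$ of them immerses in a cube with $2^m$ sheets. We use $m$ further tori to record a codeword for each sheet. The code ensures that at most eight sheets still come near any given point, and a single disk of bounded area then has room to separate these.

Section 2 derives both theorems from two model embeddings and states the separation result behind them. Section 3 proves this result and constructs the model embeddings.

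## 2. Reduction to a Separation Problem

We freely rescale embeddings by multiplying all symplectic forms by one constant. By the theorem of Greene and Shiohama [GS], diffeomorphic connected symplectic surfaces of the same finite area are symplectomorphic. Thus disks may be replaced by rectangles. Also, $\Sigma(a)$ embeds into every connected genus one surface of finite type and area greater than $a$, since such a surface contains a once-punctured torus of area $a$.

We start with explicit forms of two known constructions. The first is a version of Traynor's wrapping [Tr]. The second is a version of the Main Lemma of [Gu], with Polterovich's linear map and Guth's method of avoiding the puncture.

**Lemma 2.1.** *If $b,L\ge1$, then $D(1)\times D(bL)\hookrightarrow D(2b)\times D(2L)$.*

*Proof.* Describe the domain by $x\in(0,1)\times(0,bL)$ and $y\in(0,1)^2$, and let $N=\lceil b\rceil$. Suppose that two points of the $x$-rectangle differ by $j(N,0)+l(1,L)$ with $j,l\in\mathbb Z$. Then $jN+l=0$ and $|l|<N$, so $j=l=0$. Hence, writing $x=s_1(N,0)+s_2(1,L)$, we may reduce $s_1,s_2$ modulo one without losing injectivity. Since
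$$dx_1\wedge dy_1+dx_2\wedge dy_2=ds_1\wedge d(Ny_1)+ds_2\wedge d(y_1+Ly_2),$$
the domain embeds into a product of annuli of areas $N\le2b$ and $1+L\le2L$. $\square$

**Lemma 2.2.** *If $a\ge1$ and $L>0$, then $D(a)\times D(L)\hookrightarrow\Sigma(1)\times D(3aL)$.*

*Proof.* Describe the domain by $x\in(0,1)^2$ and $y\in(0,a)\times(0,L)$. In the coordinates
$$q=x_1+2y_2,\qquad p=y_1,\qquad q'=y_1+x_2/2,\qquad p'=2y_2,$$
the symplectic form is $dq\wedge dp+dq'\wedge dp'$. The point $(q',p')$ lies in a rectangle of area $(2a+1)L\le3aL$. Once it is fixed, $q$ and $p$ are confined to open intervals of lengths $1$ and $1/2$.

Choose a smooth function $f$ with $f(q+1)=f(q)+1$, $f(0)=0$, $f'\ge1/2$ and $f'(0)\ge a$. The area-preserving map
$$(q,p)\mapsto\big(f(q),\,p/f'(q)\big)\in\mathbb R^2/\mathbb Z^2$$
is injective on each such product of intervals. It misses the origin, because $f(q)\in\mathbb Z$ implies $q\in\mathbb Z$, and then $0<p/f'(q)<1$. $\square$

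Iterating Lemma 2.2, we find that a polydisk $Q$ with $m+1$ factors, all of area at least one, satisfies
$$Q\hookrightarrow\Sigma(1)^m\times D\big(3^m\operatorname{vol}(Q)\big).\tag{1}$$

*Proof of Theorem 1.2, assuming Proposition 1.4.* We may suppose that $n\ge2$ and $a_1=\min a_i=1$, so that all $b_i\ge1$. Put $L_i=\prod_{j\ge i}(3b_j)$. By (1) and Proposition 1.4,
$$P(a)\hookrightarrow D(1)\times\Sigma(1)^{n-2}\times D(L_1)\hookrightarrow D(K)^{n-1}\times D(KL_1).$$
For $i<n$ we have $L_i=(6b_i)(L_{i+1}/2)$, so Lemma 2.1 gives
$$D(1)\times D(L_i)\hookrightarrow D(12b_i)\times D(L_{i+1}).$$
Applying these maps in turn yields $D(1)^{n-1}\times D(L_1)\hookrightarrow P(12b)$. Rescaling by $K$ proves the theorem with $C=12K$. $\square$

For Theorem 1.3 we need a second model embedding.

**Proposition 2.3.** *For each integer $s\ge1$ there is a constant $K_s\ge1$ such that, whenever $1\le k\le sm$ and $w\ge1$,*
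$$D(1)\times\Sigma(1)^m\times B^{2k}(kw)\hookrightarrow D(K_s)^{m+1}\times D(K_sw)^k.$$

Assuming Propositions 1.4 and 2.3, we first remove the auxiliary tori.

**Lemma 2.4.** *There is a constant $M$ such that for all $k\ge1$ and $g\ge1$, the product $D(1)\times B^{2k}(kg)$ embeds into a polydisk of volume at most $(Mg)^k$ whose smallest factor has area at most $K$.*

*Proof.* We use induction on $k$, and write $c=kg$. If $k<10K$, the polydisk $D(1)\times D(c)^k$ works as long as $M\ge10K$.

Otherwise put $m=\lfloor k/K\rfloor$ and $l=k-m-3$. Then $1\le m\le k/2$ and $1\le l\le2Km$. We have
$$B^{2k}(c)\subset D(c)^3\times B^{2m}(c)\times B^{2l}(c),$$
and by (1) and Proposition 1.4,
$$D(1)\times D(c)^3\hookrightarrow D(K)^3\times D(9c^3).$$

Set aside the first copy of $D(K)$. Since $c/(Km)\ge1$, the rescaled induction hypothesis embeds the product of the second copy with $B^{2m}(c)$ into a polydisk $Q$ of volume at most $K(Mc/m)^m$. All factors of $Q$ have area at least $K$ by non-squeezing. Hence (1), rescaled, gives
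$$Q\hookrightarrow\Sigma(K)^m\times D(3^m\operatorname{vol}(Q)).$$
With the third copy, Proposition 2.3 gives
$$D(K)\times\Sigma(K)^m\times B^{2l}(c)\hookrightarrow D(KK_{2K})^{m+1}\times D(KK_{2K}\,c/l)^l.$$

We have reached a polydisk with a factor $D(K)$ and with volume at most
$$9K^2\,3^m\,(KK_{2K})^{k}\,M^m\,g^k\;k^3\,(k/m)^m\,(k/l)^l.$$
Since $k^3\le8^k$ and each of the last two factors is at most $e^k$, this is at most $(M_0\sqrt M\,g)^k$, where $M_0$ depends only on $K$ and $K_{2K}$. Take $M=\max\{10K,M_0^2\}$. $\square$

The next lemma uses the following theorem of O. Buse and R. Hind [BH], together with their method of changing two axes at a time. If $E(a_1,a_2)\hookrightarrow E(a_1',a_2')$, then
$$E(a_1,a_2,a_3,\dots,a_k)\hookrightarrow E(\lambda a_1',\lambda a_2',\lambda a_3,\dots,\lambda a_k)$$
for all $a_3,\dots,a_k>0$ and all $\lambda>1$.

**Lemma 2.5.** *If $a_1\cdots a_k\le h^k$, then $E(a_1,\dots,a_k)\hookrightarrow B^{2k}(17h)$.*

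*Proof.* If all $a_i<4h$, this is an inclusion. Otherwise we may reorder so that $a_1\le h$ and $a_2\ge4h$. Lemma 2.1, rescaled by $a_1$, with $b=4h/a_1$ and $L=a_2/(4h)$, gives
$$E(a_1,a_2)\subset P(a_1,a_2)\hookrightarrow P\big(8h,\,a_1a_2/(2h)\big)\subset E(16h,\,a_1a_2/h).$$
Set aside the axis $16h$. The other $k-1$ axes have product at most $h^{k-1}$, so we can repeat the step. The theorem of Buse and Hind, with $\lambda$ close enough to one, allows us to compose these finitely many steps. $\square$

*Proof of Theorem 1.3, assuming Propositions 1.4 and 2.3.* The case $n=1$ is trivial, so let $n\ge2$. Let $w\in\Omega$ maximize $\prod w_i$. By convexity and the first order condition at $w$,
$$\prod_i[0,w_i]\subset\Omega\subset\Big\{x\in\mathbb R^n_{\ge0}\ \Big|\ \sum_i x_i/w_i\le n\Big\}.$$
Therefore $\prod w_i\le\operatorname{vol}(\Omega)\le e^n\prod w_i$.

For the first statement, put $b_i=e(w_i+d(\Omega))$. Then $b\in2e\,\Omega$, and Theorem 1.2 gives $P(a)\hookrightarrow P(Cb)\subset X_{2eC\Omega}$.

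For the second, rescale and reorder so that $c(\Omega)=1$ is the intercept on the first axis. Then $w_1\ge1/n$, all $b_i\ge1$, and
$$X_\Omega\subset D(1)\times E(nw_2,\dots,nw_n).$$
Put $k=n-1$ and $g=(\prod b_i)^{1/k}\ge1$. The product of the axes of this ellipsoid is at most $n^{k+1}g^k\le(4kg)^k$. By Lemmas 2.5 and 2.4, $X_\Omega$ embeds into a polydisk with smallest factor at most $K$ and volume at most $(68M)^k\prod b_i$. Theorem 1.2 embeds this polydisk into $P(C\max\{K,68M\}\,b)$. $\square$

Both model embeddings will come from one statement about families of Hamiltonian diffeomorphisms.

**Definition 2.6.** A set $U\subset\mathbb R^k$ is *$(m,T)$-separable* if there are a symplectic manifold $W$, open subsets $F,F'\subset W$ with
$$D(1)\times\Sigma(1)^m\hookrightarrow F,\qquad F'\hookrightarrow D(T)\times\Sigma(T)^m,$$
and smooth functions $H_1,H_2,H_3$ on $\mathbb R^k\times W$, with the following properties.

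* Each $H_\nu(x,\cdot)$ has a complete Hamiltonian flow, and $|\partial H_\nu/\partial x_i|\le T$ for all $\nu$ and $i$.
* Let $\phi_x$ be the result of applying the time-one maps of $H_1(x,\cdot)$, $H_2(x,\cdot)$, $H_3(x,\cdot)$ in this order. Then $\phi_x(F)\subset F'$ for all $x$.
* If $x,x'\in U$ and $x-x'\in\mathbb Z^k\setminus\{0\}$, then $\phi_x(F)\cap\phi_{x'}(F)=\emptyset$. $\oslash$

Write $|x|_1=\sum|x_i|$ and $U_k=\{x\in\mathbb R^k\mid|x|_1\le2k\}$.

**Proposition 2.7.** *For each integer $s\ge1$ there is a constant $T=T(s)\ge1$ such that $U_k$ is $(m,T)$-separable whenever $1\le k\le sm$.*

It remains to establish the three propositions.

## 3. Proofs of Propositions 1.4, 2.3 and 2.7

We write $\|t\|$ for the distance from $t$ to $\mathbb Z$. For the form $\lambda\,dq\wedge dp$, our convention for Hamilton's equations is $\dot q=\lambda^{-1}\partial H/\partial p$ and $\dot p=-\lambda^{-1}\partial H/\partial q$.

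Fix $s\ge1$, and define $\delta>0$ by $(2\delta)^{1/80}=2^{-7s-2}$. The first lemma is the Gilbert–Varshamov argument for random linear codes, with the circle as alphabet.

**Lemma 3.1.** *If $1\le k\le sm$, there are $t_1,\dots,t_m\in[0,1]^k$ such that for each nonzero $v\in\mathbb Z^k$ with $|v|_1\le5k$, fewer than $m/80$ indices $j$ satisfy $\|t_j\cdot v\|\le\delta$.*

*Proof.* Choose the $t_j$ independently and uniformly. For a fixed nonzero integer vector $v$, the numbers $t_j\cdot v$ are independent and uniform modulo one. So the condition fails for $v$ with probability at most
$$2^m(2\delta)^{m/80}=2^{-(7s+1)m}.$$
The number of vectors to be considered is at most $2^k\binom{6k}{k}\le2^{7k}\le2^{7sm}$. Hence the total probability of failure is less than one. $\square$

Next we represent each letter $\theta\in\mathbb R/\mathbb Z$ by a wavy grid in the plane. Put
$$G_\eta=\{(q,p)\in\mathbb R^2\mid\|q\|<\eta\text{ or }\|p\|<\eta\},\qquad h(t)=\tfrac1{10}\sin2\pi t.$$
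Let $g_\theta$ be the shear $(q,p)\mapsto(q,\,p-h(q-\theta))$ followed by the shear $(q,p)\mapsto(q-h(p-\theta),\,p)$.

**Lemma 3.2.** *There are $\eta\in(0,1/20)$ and a smooth function $f:\mathbb R/\mathbb Z\times\mathbb R^2/\mathbb Z^2\to[0,1]$, depending only on $\delta$, such that*

* *$f(\theta,z)=1$ if $z\in g_\theta(G_\eta)$;*
* *for each $z$, the set $\{\theta\mid f(\theta,z)>0\}$ is covered by four arcs of length at most $\delta$.*

*Proof.* For $\eta<1/20$ and $c\in\mathbb R$, the set of $y\in[-\frac1{10},\frac1{10}]$ with $\|c+y\|<2\eta$ is an interval of length at most $4\eta$, possibly empty. By uniform continuity of $\arcsin$, we can choose $\eta$ so that for every $c$ the set
$$\{t\in\mathbb R/\mathbb Z\mid\|c+h(t)\|<2\eta\}$$
is covered by two arcs of length at most $\delta/3$.

Let $\psi$ be a smooth $\mathbb Z^2$-periodic function with values in $[0,1]$, equal to one on $G_\eta$ and to zero outside $G_{2\eta}$. Put $f(\theta,z)=\psi(g_\theta^{-1}(z))$. The first property is immediate.

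For the second, fix $z=(q,p)$. We have $g_\theta^{-1}(z)=(\tilde q,\tilde p)$, where
$$\tilde q=q+h(p-\theta),\qquad\tilde p=p+h(\tilde q-\theta).$$
The condition $\|\tilde q\|<2\eta$ confines $\theta$ to two arcs of length at most $\delta/3$. The map $\theta\mapsto\tilde q-\theta$ has degree $-1$ and derivative at most $-1+\pi/5<-1/3$. It is therefore a diffeomorphism of the circle with $3$-Lipschitz inverse. So the condition $\|\tilde p\|<2\eta$ confines $\theta$ to two arcs of length at most $\delta$. One of the two conditions holds whenever $f(\theta,z)>0$. $\square$

**Proposition 2.7.** *For each integer $s\ge1$ there is a constant $T=T(s)\ge1$ such that $U_k$ is $(m,T)$-separable whenever $1\le k\le sm$.*

*Proof.* Take $t_1,\dots,t_m$, $\eta$ and $f$ from Lemmas 3.1 and 3.2. Let $\Lambda\ge1$ bound the absolute values of the first partial derivatives of $f$, and put
$$A=\max\{1/\eta,\,512\Lambda^2\},\qquad T=4A.$$
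These constants depend only on $s$.

*Step 1: the manifold.* Let $N=\lceil\sqrt m\,\rceil$, and give the torus $\mathbb T=\mathbb R^2/N\mathbb Z^2$ the form $(A/m)\,dq\wedge dp$. Its area lies between $A$ and $4A$. The image $G\subset\mathbb T$ of $G_\eta$ is the complement of $N^2$ disjoint closed squares, and its area is at least $2\eta A\ge2$. Hence $\Sigma(1)\hookrightarrow G$.

Let $\mathbb T^*=\mathbb T\setminus\{(\frac12,\frac12)\}$, and put
$$W=\mathbb R\times(0,1)\times\mathbb T^m,\qquad F=(0,1)^2\times G^m,\qquad F'=(0,9)\times(0,1)\times(\mathbb T^*)^m.$$
We denote points of $W$ by $(q_0,p_0,z)$, with $z_j=(q_j,p_j)$, and use the form $dq_0\wedge dp_0$ on the first two coordinates. The sets $F$ and $F'$ admit the embeddings required in Definition 2.6.

*Step 2: writing the codeword.* Put
$$H_1=-\frac{A}{20\pi m}\sum_{j=1}^m\cos2\pi(q_j-t_j\cdot x),\qquad H_2=\frac{A}{20\pi m}\sum_{j=1}^m\cos2\pi(p_j-t_j\cdot x).$$
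Their derivatives with respect to each $x_i$ are at most $A/10$ in absolute value. Together, their time-one maps apply $g_{t_j\cdot x}$ to the $j$-th torus. Define
$$u(x,z)=\frac1m\sum_{j=1}^mf(t_j\cdot x,\,z_j).$$
Then $u(x,\cdot)=1$ on the image of $F$ under these two maps, and
$$\Big|\frac{\partial u}{\partial x_i}\Big|\le\Lambda,\qquad\Big|\frac{\partial u}{\partial q_j}\Big|,\ \Big|\frac{\partial u}{\partial p_j}\Big|\le\frac\Lambda m.\tag{2}$$

*Step 3: few codewords are near any point.* By mollifying a function of $|x|_1$, choose a smooth $\rho:\mathbb R^k\to[0,1]$ with $\rho=1$ on $U_k$, with $\rho(x)=0$ for $|x|_1\ge2k+1$, and with $|\partial\rho/\partial x_i|\le2$.

We claim that for every $x$ and $z$, at most eight points $y\in x+\mathbb Z^k$ satisfy both $\rho(y)>0$ and $u(y,z)\ge1/2$. The argument is that of the Johnson bound [Jo].

Let $I_{j1},\dots,I_{j4}$ be the arcs given by Lemma 3.2 for the point $z_j$. If $y$ satisfies the two conditions, then $f(t_j\cdot y,z_j)>0$ for at least $m/2$ indices $j$. For each of these, choose one $l$ with $t_j\cdot y\in I_{jl}$. The resulting pairs $(j,l)$ form a set
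$$J_y\subset\{1,\dots,m\}\times\{1,2,3,4\},\qquad|J_y|\ge m/2.$$
If $y'\ne y$ is another such point, then $y-y'$ is a nonzero integer vector with $|y-y'|_1\le4k+1\le5k$. Each $(j,l)\in J_y\cap J_{y'}$ satisfies $\|t_j\cdot(y-y')\|\le\delta$, so $|J_y\cap J_{y'}|<m/80$ by Lemma 3.1. By inclusion–exclusion, nine such sets would have a union of size at least
$$9\cdot\frac m2-36\cdot\frac m{80}>4m,$$
which is impossible. This proves the claim.

*Step 4: ranking the nearby codewords.* Let $\prec$ be the lexicographic order on $\mathbb R^k$. Choose a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac12]$, $\chi=1$ on $[\frac34,\infty)$ and $|\chi'|\le8$. Define
$$\beta(x,z)=\sum_{v\in\mathbb Z^k,\ v\prec0}\rho(x+v)\,\chi\big(u(x+v,z)\big),\qquad H_3=p_0\,\beta(x,z).$$
The sum is locally finite, so $\beta$ is smooth. By Step 3, at most eight terms are nonzero at any point. The other terms have zero differential there, since they are nonnegative functions which vanish at that point. It follows from (2) that
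$$0\le\beta\le8,\qquad\Big|\frac{\partial\beta}{\partial x_i}\Big|\le8(2+8\Lambda)\le T,\qquad\Big|\frac{\partial\beta}{\partial q_j}\Big|,\ \Big|\frac{\partial\beta}{\partial p_j}\Big|\le\frac{64\Lambda}m.$$

The flow of $H_3(x,\cdot)$ is complete, preserves $p_0$ and $\beta(x,\cdot)$, and increases $q_0$ by $\beta(x,z)$ in time one. For $j\ge1$ it changes each of $q_j,p_j$ by at most $64\Lambda/A\le1/8$. By (2), it therefore changes $u(x,\cdot)$ by at most $128\Lambda^2/A\le1/4$. We conclude that every $(q_0,p_0,z)\in\phi_x(F)$ satisfies
$$u(x,z)\ge\tfrac34,\qquad0<q_0-\beta(x,z)<1.\tag{3}$$
Moreover, for each $j\ge1$, one of $\|q_j\|,\|p_j\|$ is less than $\eta+\frac1{10}+\frac18<\frac12$. Hence $\phi_x(F)\subset F'$.

*Step 5: disjointness.* Suppose that $x,x'\in U_k$, that $x-x'\in\mathbb Z^k$ and $x'\prec x$, and that $(q_0,p_0,z)$ lies in both $\phi_x(F)$ and $\phi_{x'}(F)$. The order is translation invariant, so
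$$\beta(x,z)-\beta(x',z)=\sum_{y\in x+\mathbb Z^k,\ x'\preceq y\prec x}\rho(y)\,\chi\big(u(y,z)\big).$$
All terms are nonnegative, and the term $y=x'$ equals one by the first part of (3). Thus $\beta(x,z)-\beta(x',z)\ge1$. But the second part of (3), applied to $x$ and to $x'$, gives $|\beta(x,z)-\beta(x',z)|<1$. This contradiction completes the proof. $\square$

To apply Proposition 2.7, we turn the parameters $x_i$ into functions on surfaces.

**Lemma 3.3.** *Take the data of Definition 2.6. Let $\xi$ be a smooth function on a symplectic surface $S$. Let $S_0\subset S$ be an open set such that the Hamiltonian trajectories of $\xi$ starting in $S_0$ exist for $|t|\le3T$. Then there is a symplectic embedding*
$$\Phi:S_0^k\times F\to S^k\times F',\qquad\Phi(\zeta,y)=\big(\tilde\zeta,\,\phi_x(y)\big),\qquad x=\big(\xi(\zeta_1),\dots,\xi(\zeta_k)\big),$$
*where $\tilde\zeta_i$ is obtained from $\zeta_i$ by the flow of $\xi$ for a time of absolute value at most $3T$. In particular, $\xi(\tilde\zeta_i)=x_i$.*

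*Proof.* Consider the Hamiltonian $H_\nu(\xi(\zeta_1),\dots,\xi(\zeta_k),y)$ on $S^k\times W$. The $i$-th component of its vector field is $\partial H_\nu/\partial x_i$ times the Hamiltonian vector field of $\xi$. So $x$ is conserved, $y$ follows the flow of $H_\nu(x,\cdot)$, and in unit time $\zeta_i$ follows the flow of $\xi$ for a time of absolute value at most $T$. The composition of the three time-one maps is therefore defined on $S_0^k\times F$ and has the stated form. $\square$

**Proposition 1.4.** *There is an integer $K\ge2$ such that $D(1)\times\Sigma(1)^r\hookrightarrow D(K)^{r+1}$ for every $r\ge0$.*

*Proof.* We first describe an immersed surface of the kind used in [Gu, Lemma 3.1]. For $\tau\ge1$, consider the planar open sets
$$S_-=\big((-3,3)\times(-4\tau,4\tau)\big)\setminus\{1\le|q|\le2,\ |p|\le3\tau\},\qquad S_+=(-3,3)\times(-3\tau,3\tau).$$
Their intersection has three components. Let $S$ be the surface obtained by gluing $S_-$ to $S_+$ along the two components on which $|q|>2$. It comes with an area-preserving immersion $\iota$ into a rectangle of area $48\tau$, whose double points lie over the middle component.

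Choose a smooth $\xi_0:\mathbb R\to[0,1]$ with $\xi_0(q)=1$ for $|q|\le1$, $\xi_0(q)=0$ for $|q|\ge2$, and $|\xi_0'|\le2$. Define $\xi=0$ on $S_-$ and $\xi=\xi_0(q)$ on $S_+$. Then
$$\iota(\zeta)=\iota(\zeta')\text{ and }\zeta\ne\zeta'\quad\Longrightarrow\quad|\xi(\zeta)-\xi(\zeta')|=1.\tag{4}$$

Let $S_0\subset S$ be the union of $S_-$ and the part of $S_+$ where $|p|<\tau$. It is a rectangle with two holes, together with a band joining the two holes. So it has genus one, and its area exceeds one. Hence $\Sigma(1)\hookrightarrow S_0$. The flow of $\xi$ is stationary on $S_-$, and on $S_+$ it is vertical with speed at most two. Trajectories starting in $S_0$ therefore exist for $|t|\le\tau$.

Take $\tau=1$ first. On $S_0\times(0,1)^2$, the time-one map of $p_0\,\xi$ is defined and increases $q_0$ by $\xi$. By (4), its composition with $\iota\times\mathrm{id}$ is injective. Rescaling, we recover Guth's lemma in the form
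$$\Sigma(a)\times D(a)\hookrightarrow D(48a)\times D(2a).\tag{5}$$

Now let $T=T(1)$, $\tau=3T$ and $m=\lfloor r/2\rfloor$. We claim that
$$D(1)\times\Sigma(1)^{2m}\hookrightarrow D(144T)^m\times D(T)\times\Sigma(T)^m.\tag{6}$$
This is trivial for $m=0$. Otherwise, apply Proposition 2.7 and Lemma 3.3 with $k=m$. The left side of (6) embeds into $S_0^m\times F$, so it suffices to show that the symplectic immersion $(\iota^m\times\mathrm{id})\circ\Phi$ is injective.

Suppose that $(\zeta,y)$ and $(\zeta',y)$ lie in the image of $\Phi$, with $\zeta\ne\zeta'$ and $\iota(\zeta_i)=\iota(\zeta_i')$ for all $i$. The vectors $x=(\xi(\zeta_i))_i$ and $x'=(\xi(\zeta_i'))_i$ lie in $[0,1]^m\subset U_m$. By (4), their difference is a nonzero integer vector. But $y\in\phi_x(F)\cap\phi_{x'}(F)$, contrary to separability. This proves (6).

After applying (6) to $D(1)\times\Sigma(1)^r$, we have $m+1$ disks and at most $m+1$ punctured tori, each of area at most $144T$. Pair every torus with a different disk and apply (5) with $a=144T$. Any integer $K\ge48\cdot144\,T$ then works. $\square$

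**Proposition 2.3.** *For each integer $s\ge1$ there is a constant $K_s\ge1$ such that, whenever $1\le k\le sm$ and $w\ge1$,*
$$D(1)\times\Sigma(1)^m\times B^{2k}(kw)\hookrightarrow D(K_s)^{m+1}\times D(K_sw)^k.$$

*Proof.* There is an area-preserving embedding of $D(kw)$ into $(0,\infty)\times(0,w)$ whose first coordinate at $z$ is less than $\pi|z|^2/w+1$. This is the standard map sending concentric circles to nested rounded rectangles; see [Tr] and [Sc]. Its $k$-fold product embeds $B^{2k}(kw)$ into the set of $(q,p)\in\mathbb R^k\times\mathbb R^k$ with $q\in U_k$ and $p\in(0,w)^k$.

Let $T=T(s)$, and apply Proposition 2.7 and Lemma 3.3 with $S=\mathbb R^2$, $S_0=\mathbb R\times(0,w)$ and $\xi=q$. The map $\Phi$ preserves each of the $k$ coordinates $q$ of the ball and changes each corresponding $p$ by at most $3T$.

Now reduce $q\in U_k$ modulo $\mathbb Z^k$. By separability, this identifies no two points of the image. We obtain an embedding into
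$$\big(\mathbb R/\mathbb Z\times(-3T,\,w+3T)\big)^k\times F'.$$
Each annulus has area at most $(1+6T)w$. By Proposition 1.4,
$$F'\hookrightarrow D(T)\times\Sigma(T)^m\hookrightarrow D(KT)^{m+1}.$$
Take $K_s=\max\{KT,\,1+6T\}$. $\square$

Dilation by $C$ multiplies volume by $C^n$, so Theorem 1.2 does not say that a fixed fraction of the target can be filled. This suggests a finer problem.

**Question.** Is there a constant $C$ such that, in every dimension, $P(a)\hookrightarrow P(b)$ whenever $C\min a_i\le\min b_i$ and $C\prod a_i\le\prod b_i$?

## References

[AMO] S. Artstein-Avidan, V. Milman and Y. Ostrover, The M-ellipsoid, symplectic capacities and volume, *Comment. Math. Helv.* 83 (2008).

[BH] O. Buse and R. Hind, Symplectic embeddings of ellipsoids in dimension greater than four, *Geom. Topol.* 15 (2011); arXiv:1112.1452.

[GS] R. E. Greene and K. Shiohama, Diffeomorphisms and volume-preserving embeddings of noncompact manifolds, *Trans. Amer. Math. Soc.* 255 (1979).

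[Gr] M. Gromov, Pseudo holomorphic curves in symplectic manifolds, *Invent. Math.* 82 (1985).

[Gu] L. Guth, Symplectic embeddings of polydisks, *Invent. Math.* 172 (2008); arXiv:0709.1957.

[GH] J. Gutt and M. Hutchings, Symplectic capacities from positive $S^1$-equivariant symplectic homology, *Algebr. Geom. Topol.* 18 (2018); arXiv:1707.06514.

[HK] R. Hind and E. Kerman, New obstructions to symplectic embeddings, *Invent. Math.* 196 (2014); arXiv:0906.4296.

[Jo] S. M. Johnson, A new upper bound for error-correcting codes, *IRE Trans. Inform. Theory* 8 (1962).

[PV] Á. Pelayo and S. Vũ Ngọc, Hofer's question on intermediate symplectic capacities, *Proc. Lond. Math. Soc.* 110 (2015); arXiv:1210.1537.

[Sc] F. Schlenk, *Embedding Problems in Symplectic Geometry*, de Gruyter, 2005.

[Tr] L. Traynor, Symplectic packing constructions, *J. Differential Geom.* 42 (1995).
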